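\documentclass[11pt]{amsart}
\usepackage{amssymb}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{corl}[thm]{Corollary}
\newtheorem{problem}[thm]{Problem}
\theoremstyle{definition}
\newtheorem{rem}{Remark}
\numberwithin{equation}{section}
\def\C{\mathbb C}\def\Z{\mathbb Z}\def\P{\mathbb P}\def\BB{\mathcal B}
\def\GL{{\rm GL}}\def\Sp{{\rm Sp}}
\renewcommand{\ge}{\geqslant}\renewcommand{\le}{\leqslant}

\title[Representations of discriminant complement groups]{Linear representations of fundamental groups of spaces of smooth hypersurfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We classify the irreducible representations of small dimension of the fundamental group of the space of smooth hypersurfaces of degree $d\ge3$ in $\P^n$, for $n\ge2$ and $(d,n)\ne(3,2)$. Up to a character, they come from the cohomology of the hypersurface and of its cyclic cover. The classification holds in a range which is quadratic in the middle Betti number and asymptotically optimal as $d\to\infty$.

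\smallskip\noindent
{\bf AMS Subject Classification\ \ } Primary: 20F36, 14D05; secondary: 14J70.

\smallskip\noindent
{\bf Keywords\ \ } Discriminant complements, braid groups, linear representations, monodromy.
\end{abstract}

\maketitle

\section{Introduction}

Let $d\ge3$ and $n\ge2$. We denote by $U=U_{d,n}$ the space of forms $f\in\C[z_0,\dots,z_n]$ of degree $d$ which define a smooth hypersurface $X_f\subset\P^n$, and by $\Pi=\Pi_{d,n}$ its fundamental group. The group $\Pi$ acts on the primitive cohomology of $X_f$, and on the eigenspaces of the cohomology of the cyclic cover $y^d=f$. This gives $d$ representations, of almost equal dimensions. The image of the first one was determined by Beauville~\cite{Be}, the others were studied by Carlson and Toledo~\cite{CT}, and a presentation of $\Pi$ was found by L\"onne~\cite{Lo2}.

It is natural to ask whether $\Pi$ has any other small representations. For braid groups the corresponding question was answered by Formanek~\cite{Fo} and Sysoeva~\cite{Sy}. For the mapping class group of genus $g$ it was answered in dimensions less than $2g$ by Franks and Handel~\cite{FH}, up to $3g-3$ by Korkmaz~\cite{Ko}, and up to $4g-4$ in~\cite{KSZZ}. For $\Pi$, the question underlies the group-theoretic rigidity predicted by Farb~\cite[Guiding Principle~1.2 and Question~4.2]{Fa}. The closest recent results concern special families. Baldi, Farb, Javanpeykar and Stover~\cite{BFJS} found a characteristic subgroup of the fundamental group of the moduli space of cubic surfaces, and Ding, Si and Sun~\cite{DSS} studied the rigidity of certain period maps. To our knowledge, the small representations of $\Pi$ have not been classified before.

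In this paper we show that, up to characters, the $d$ representations above are the smallest irreducible ones, and that the next one has dimension of the order of the square of theirs (Theorems~\ref{main1} and~\ref{main2}). Our strategy is the one by which Paris and Soroko~\cite{PS} classified the endomorphisms of the Artin groups of type $B_n$, and which has its roots in the work of Castel~\cite{Ca}. One restricts a homomorphism to a subgroup of braid type where a classification is available, recognizes a standard homomorphism multiplied by a commuting factor, and controls the remaining generators through centralizers. Here the known classification is Formanek's. The main new step is an explicit formula for the commuting factor, which shows that every generator of $\Pi$ centralizes it.

Section~\ref{sec2} contains the statements and Section~\ref{sec3} the preliminaries. The two theorems are proved in Sections~\ref{sec4} and~\ref{sec5}, and their corollaries in Section~\ref{sec6}. We end with some remarks and open questions.

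\section{Definitions and statements}\label{sec2}

\subsection{Key definitions}
Throughout, $d\ge3$, $n\ge2$ and $(d,n)\ne(3,2)$. Representations are complex and finite-dimensional.

The complement of $U$ is the irreducible discriminant hypersurface. A \emph{meridian} is a loop which encircles it once near a smooth point. Meridians are pairwise conjugate and generate $\Pi$. The winding number of the discriminant sends each of them to $1\in\Z$, so for every $\lambda\in\C^*$ there is a unique character of $\Pi$ sending the meridians to $\lambda$. A \emph{twist} of a representation is its tensor product with a character. A homomorphism from $\Pi$ is \emph{cyclic} if its image is cyclic.

Let $H_0$ be the monodromy representation on $H^{n-1}_{\rm prim}(X_f,\C)$. Let $Y_f\subset\P^{n+1}$ be the hypersurface $y^d=f$, and let $\zeta=e^{2\pi i/d}$. For $1\le j\le d-1$, let $H_j\subset H^n(Y_f,\C)$ be the $\zeta^j$-eigenspace of $y\mapsto\zeta y$. Set
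\[
\beta=\bigl\lceil (d-1)^{n+1}/d\bigr\rceil .
\]
If $n$ is even, then $\dim H_0=\beta-1$ and $\dim H_j=\beta$ for $j\ne0$. If $n$ is odd, these two values are exchanged.

We call a representation of $\Pi$ \emph{standard} if it is a character or a twist of some $H_j$. We denote by $N=N(d,n)$ the supremum of the integers $r$ such that all irreducible representations of $\Pi$ of dimension at most $r$ are standard.

\subsection{Results on representations}

\begin{thm}\label{main1}
Every irreducible representation of $\Pi$ of dimension at most $\beta$ is standard. The representations $H_0,\dots,H_{d-1}$ are irreducible, and none of them is a twist of another.
\end{thm}

\begin{thm}\label{main2}
There is an absolute constant $c>0$ such that $N\ge c\beta^2$. Moreover, $N/\beta^2\to1/2$ as $d\to\infty$, uniformly in $n$. Explicitly, an irreducible representation $V$ of $\Pi$ is standard in each of the following cases.
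\begin{enumerate}
\item We have $d\ge14$ and $\dim V<\binom k2(l-1)^2(d-1)^{2n-2}$, for some integers $k\ge2$ and $l\ge5$ with $k(l+1)\le d$.
\item We have $n\ge8$ and $\dim V<25\,(d-1)^{2n-14}$.
\end{enumerate}
\end{thm}

For example, for plane curves of degree $100$ the $H_j$ have dimensions $9702$ and $9703$, and there is no irreducible representation of dimension between $9704$ and $28\cdot10^6$.

\subsection{Results on homomorphisms and families}

\begin{corl}\label{cor1}
The group $\Pi_{d,n}$ determines the pair $(d,n)$. The kernel of the action of $\Pi$ on $\P(H_0)$ is a characteristic subgroup, and so is the kernel of its action on $\P(H_1)\times\dots\times\P(H_{d-1})$.
\end{corl}

For cubic surfaces, a statement of the last kind is proved in~\cite{BFJS}. Part~(2) of the next corollary contains Farb's group-theoretic rigidity for Jacobians of plane curves and for intermediate Jacobians of cubic threefolds, up to a sign.

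\begin{corl}\label{cor2}
\begin{enumerate}
\item If $2h<\beta-1$, then every homomorphism from $\Pi$ to the mapping class group of the closed orientable surface of genus $h$ is cyclic.
\item Let $n$ be even, $2g=\beta-1$ and $h\le g$. If $\varphi\colon\Pi\to\Sp_{2h}(\Z)$ is not cyclic, then $h=g$, and $\varphi$ is conjugate in $\GL_{2g}(\Z)$ to the monodromy on $H^{n-1}(X_f,\Z)$, or to its twist by the character with $\lambda=-1$.
\end{enumerate}
\end{corl}

\begin{corl}\label{cor3}
Let $\sigma=(n+1)(d-2)$.
\begin{enumerate}
\item If $\sigma\ge2d-1$, then every connected covering of $U$ of degree at most $N$ is obtained by extracting a root of the discriminant.
\item If $\sigma\ge3d-1$, then every holomorphic family over $U$ of principally polarized abelian varieties of dimension at most $N/2$ is isotrivial.
\end{enumerate}
\end{corl}

\section{Preliminaries}\label{sec3}

A \emph{diagram} is a finite simple graph with an acyclic orientation. Subdiagrams and paths are always \emph{induced} subgraphs. Two sets of vertices are \emph{orthogonal} if they are disjoint and no edge joins them. With a diagram $\Gamma$ we associate the group $G[\Gamma]$ generated by its vertices, subject to the following relations:
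\begin{itemize}
\item $vw=wv$ if $v$ and $w$ are not adjacent;
\item $vwv=wvw$ if $v$ and $w$ are adjacent (we then say that they \emph{braid});
\item $uvwu=vwuv$ for each triangle $u\to v\to w$, $u\to w$.
\end{itemize}
The last relation says that $w$ commutes with $uvu^{-1}=v^{-1}uv$. The group of a path with $k$ vertices is the braid group $\BB_{k+1}$. A representation of $G[\Gamma]$ is \emph{cyclic} if all vertices have the same image, and $m(\Gamma)$ denotes the least dimension of a non-cyclic representation. We use the same letter for a group element and for the operator which represents it.

The diagram $\Gamma\otimes\Gamma'$ has the pairs $(v,v')$ as vertices. It has an arrow $(v,v')\to(w,w')$ if the two pairs are distinct and, in each coordinate, the entries are equal or joined by an arrow in this direction. Let $A_k$ be the path $1\to2\to\dots\to k$, and let $\Gamma_{d,n}=A_{d-1}^{\otimes n}$. Its vertex set is $\{1,\dots,d-1\}^n$, and $v\to w$ if and only if $w-v\in\{0,1\}^n\setminus\{0\}$. Let $\epsilon_1,\dots,\epsilon_n$ be the standard basis of $\Z^n$. A set $X\subset\{1,\dots,n\}$ will stand for the vertex $(1,\dots,1)+\sum_{i\in X}\epsilon_i$. Two such vertices are adjacent when one set contains the other, and all vertices are of this form if $d=3$.

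\begin{thm}[L\"onne~\cite{Lo1,Lo2}]\label{lonne}
Let $f_0$ be a generic small deformation of $z_1^d+\dots+z_n^d$ by terms divisible by $z_0$. The punctured line $\{f_0+tz_0^d\mid t\in\C\}\cap U$ has a geometric basis of meridians, indexed by the vertices of $\Gamma_{d,n}$, with the following properties. It identifies $G[\Gamma_{d,n}]$ with the fundamental group of the discriminant complement in a miniversal unfolding of $z_1^d+\dots+z_n^d$, and it defines a surjective homomorphism $G[\Gamma_{d,n}]\to\Pi$.
\end{thm}

(The main theorem of~\cite{Lo2} concerns $U/\C^*$; the case of $U$ is the first step of its proof.) Let $\delta$ be the ordered product of this basis. It is a large circle in the line, so it is freely homotopic to the loop $\theta\mapsto e^{i\theta}z_0^d+z_1^d+\dots+z_n^d$. The loop $\delta^d$ is an orbit of the circle action on the unfolding, hence $\delta^d$ is central in $G[\Gamma_{d,n}]$. Its image $\eta\in\Pi$ is the class of the orbit of a point of $U$ under any loop which generates $\pi_1(\GL_{n+1}(\C))$ positively.

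\begin{lem}\label{eta}
The element $\eta$ lies in a subgroup of $\Pi$ generated by $(d-2)(d-1)^{n-1}$ meridians.
\end{lem}

\begin{proof}
Set
\[
f=\begin{cases}z_0^az_1^{a+1}+z_2^d+\dots+z_n^d&\text{if }d=2a+1,\\ z_0^az_1^{a+1}z_2+z_2^d+\dots+z_n^d&\text{if }d=2a+2.\end{cases}
\]
The hypersurface $X_f$ is smooth away from the first two coordinate points. Its Milnor numbers there are $a(d-1)^{n-1}$ and $(a-1)(d-1)^{n-1}$ if $d$ is odd, and $(da+1)(d-1)^{n-2}$ and $(da-d+1)(d-1)^{n-2}$ if $d$ is even. Their sum is $\mu=(d-2)(d-1)^{n-1}$, and this is the multiplicity of the discriminant at $f$~\cite{Di}. So, for a small ball $B$ about $f$, the group $\pi_1(B\cap U)$ is generated by the $\mu$ meridians of a generic line. The circle ${\rm diag}(e^{i(a+1)\theta},e^{-ia\theta},1,\dots,1)$ fixes $f$ and generates $\pi_1(\GL_{n+1}(\C))$. Its orbits near $f$ lie in $B$ and represent $\eta$.
\end{proof}

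\begin{thm}[Gorin--Lin~\cite{GL}, Formanek~\cite{Fo}]\label{formanek}
Let $k\ge4$. The commutator subgroup of $\BB_{k+1}$ is perfect, and $\BB_{k+1}$ has no irreducible representation of dimension $r$ with $2\le r\le k-2$.
\end{thm}

We will use the following classical facts on the $H_j$; see~\cite{Gr} and~\cite[Sections 4--6]{CT}.
\begin{itemize}
\item[(H1)] $H_j$ underlies a polarized complex variation of Hodge structure. Its Hodge numbers are the dimensions of the pieces of degrees $a,a+d,a+2d,\dots$ of the Jacobian ring, for some $0\le a\le d-1$. The piece of degree $i$ is nonzero exactly for $0\le i\le\sigma=(n+1)(d-2)$.
\item[(H2)] On the cohomology of the Fermat hypersurface, the automorphism $z_0\mapsto\zeta z_0$ has no nonzero fixed vector in any $H_j$.
\item[(H3)] If $t$ is a meridian, then $t-1$ has rank at most one on $H_j$. Indeed, a node of $X_f$ has one vanishing cycle, and the $A_{d-1}$ point of $Y_f$ above it has one in each eigenspace.
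\end{itemize}
By Deligne~\cite[Proposition~1.13]{De}, a polarized complex variation of Hodge structure on $U$ is a direct sum of variations with irreducible local systems, and an irreducible local system carries at most one such variation, up to a shift.

\begin{lem}\label{Hj}
The $H_j$ are irreducible, and none of them is a twist of another.
\end{lem}

\begin{proof}
By (H1), $H_j$ is semisimple. By (H2), $\delta$ fixes no nonzero vector, so no summand is trivial. Then each summand contributes to the rank of $t-1$, and there is only one by (H3). Since $\dim H_j\ge5$, it also follows from (H3) that a twist of $H_i$ can be isomorphic to $H_j$ only if the character is trivial. Finally, the loop $\theta\mapsto e^{i\theta}f$ acts on $H_0,\dots,H_{d-1}$ by $d$ distinct scalars.
\end{proof}

We now turn to conjugacy in $G[\Gamma]$. A pair of elements is \emph{conjugate} to another pair if a single element conjugates both entries.

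\begin{lem}\label{edges}
Let $\Gamma$ be a connected diagram.
\begin{enumerate}
\item A vertex adjacent to both ends of an edge $\{a,a'\}$ commutes with $aa'a^{-1}$ or with $a^{-1}a'a$.
\item All ordered pairs of adjacent vertices are conjugate. So a representation in which two adjacent vertices commute is cyclic.
\item If $\Gamma$ contains a path with four vertices, then every non-cyclic representation has a non-cyclic composition factor.
\end{enumerate}
\end{lem}

\begin{proof}
(1) For a triangle $u\to v\to w$, the three pairs
\begin{equation}\label{tri}
\{w,\,uvu^{-1}\},\qquad\{v,\,u^{-1}wu\},\qquad\{u,\,vwv^{-1}\}
\end{equation}
are conjugate to each other, and the first one commutes.

(2) The element $aa'a$ exchanges two braiding elements $a,a'$. If $a,a',a''$ satisfy the relations of a path, then $aa'a''$ conjugates $(a,a')$ to $(a',a'')$. For a triangle as above, let $e=uvu^{-1}$. Both $e,v,w$ and $e,u,w$ satisfy the relations of a path, and $(e,v)$ and $(e,u)$ are conjugate to $(u,v)$. Thus any two edges with a common vertex are conjugate. For the last claim, note that two elements which braid and commute are equal.

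(3) If all composition factors are cyclic, then they have dimension one and the image is solvable. By Theorem~\ref{formanek}, the image of $\BB_5$ is then abelian, and (2) applies.
\end{proof}

In particular, $m(P)\ge k-1$ for a path $P$ with $k\ge4$ vertices.

\begin{lem}\label{pairs}
\begin{enumerate}
\item Let $\Gamma=\Gamma_{d,n}$, or let $\Gamma=P\otimes R$, where $P$ is a path with $k\ge3$ vertices and $R$ is connected. Then all unordered pairs of orthogonal vertices are conjugate.
\item In $G[\Gamma_{d,n}]$, the pairs~\eqref{tri} are conjugate to these pairs.
\end{enumerate}
\end{lem}

\begin{proof}
If $y$ and $y'$ braid and both commute with $e$, then $\{y,e\}$ and $\{y',e\}$ are conjugate. We call this a \emph{move}.

(1) Number the vertices of $P$ consecutively, and let $(i,v)$ and $(j,w)$ be orthogonal. By moves in the first coordinate which increase $|i-j|$, we reach $|i-j|\ge2$. Further moves then lead to $\{(1,v_0),(k,v_0)\}$, for a fixed $v_0\in R$. This covers $\Gamma_{d,n}$ for $d\ge4$. If $d=3$, two incomparable sets can be moved to two singletons. Then $\{j\}$ can be moved to $\{j'\}$ through $\{j,j'\}$, keeping the other singleton fixed.

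(2) Suppose that some vertex $y$ is adjacent to exactly one vertex of the triangle, say to $w$; the other cases are the same by~\eqref{tri}. Then two moves lead from $\{w,uvu^{-1}\}$ to $\{y,uvu^{-1}\}$ and to $\{y,v\}$.

If $u_i=w_i$ for some $i$, we take for $y$ one of $u+\epsilon_i$ and $w-\epsilon_i$. If $d\ge4$, we choose $i$ with $u_i\ne v_i$ and take one of $u-\epsilon_i$ and $v+\epsilon_i$. In both cases at least one of the two candidates is a vertex, and it has the required property.

There remains the case $d=3$, $u=\varnothing$, $w=\{1,\dots,n\}$. Since $n\ge3$, the vertex $v$ is one end of an arrow $v_1\to v_2$ with $v_1,v_2\notin\{u,w\}$. In the list
\[
uv_1u^{-1},\qquad uv_2u^{-1}=v_2^{-1}uv_2,\qquad v_2^{-1}v_1v_2=v_1v_2v_1^{-1},
\]
consecutive elements braid, and all three commute with $w$. So moves lead to a pair of the triangle $v_1\to v_2\to w$, which was treated above.
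\end{proof}

\begin{lem}\label{fork}
Let $a,a_1,a_2,a_3$ be invertible operators such that $a$ braids with each $a_i$ and the $a_i$ commute pairwise. Let $F$ be a polynomial in two non-commuting variables, whose coefficients commute with these four operators. Suppose that $F_i:=F(a_i,a)$ equals $F(a,a_i)$ and commutes with $a_j$ for all $j\ne i$. Then $F_1=F_2=F_3$, and this operator commutes with $a,a_1,a_2,a_3$.
\end{lem}

\begin{proof}
For $i\ne j$, the element $a_iaa_j$ conjugates $F_i$ to $F_j$. Since $a_j$ commutes with $F_i$ and $a_i$ commutes with $F_j$, we get $F_j=aF_ia^{-1}$. Hence $F_2=aF_1a^{-1}=F_3$, and likewise $F_1=F_3$. The last claim follows.
\end{proof}

\section{Proofs for representations of dimension at most $\beta$}\label{sec4}

We first show that a single relation determines a representation, and then that small representations satisfy it. A representation of $G[\Gamma]$ \emph{satisfies} (R) if
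\begin{equation}\tag{R}
(s_5-\lambda)(s_1-s_2)=0
\end{equation}
for some path $s_1,\dots,s_5$ in $\Gamma$ and some $\lambda\in\C$. If the representation is not cyclic, then $\lambda$ is an eigenvalue of $s_5$, so we may assume that $\lambda=1$ after a twist. We write $x_v=v-1$.

\begin{lem}\label{central}
Let $\Gamma$ be as in Lemma~\ref{pairs}(1), and let $V$ be a non-cyclic irreducible representation satisfying {\rm(R)} with $\lambda=1$. Then $x_vx_w=0$ for all orthogonal vertices $v,w$.
\end{lem}

\begin{proof}
Conjugating (R) by the Garside element of $\BB_6$, we get $(s_1-1)(s_5-s_4)=0$. Therefore
\[
y:=x_{s_1}x_{s_5}=x_{s_2}x_{s_5}=x_{s_1}x_{s_4},
\]
and $y$ commutes with $s_1,s_2,s_4,s_5$. Let $t$ be any other vertex. By Lemma~\ref{edges}(1), $t$ commutes with a conjugate $a$ of $s_1$ in $\langle s_1,s_2\rangle$, and with a conjugate $b$ of $s_5$ in $\langle s_4,s_5\rangle$. As $y=(a-1)(b-1)$, the vertex $t$ commutes with $y$. By Schur's lemma, $y$ is a scalar. It kills $s_1-s_2\ne0$, so $y=0$. Now apply Lemma~\ref{pairs}(1).
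\end{proof}

\begin{prop}\label{count}
Up to twists, $\Pi$ has at most $d$ non-cyclic irreducible representations which satisfy {\rm(R)} as representations of $G[\Gamma_{d,n}]$.
\end{prop}

\begin{proof}
Let $V$ be such a representation, with $\lambda=1$. By Lemmas~\ref{central} and~\ref{pairs}(2), we have $(e-1)(e'-1)=0$ if $\{e,e'\}$ is a pair of orthogonal vertices or one of the pairs~\eqref{tri}.

\emph{Step 1: $x_vx_wx_v=-v\,x_v$ for adjacent $v,w$.} Set $\omega(v,w)=x_v+x_v^2+x_vx_wx_v$. The braid relation says that $\omega(v,w)=\omega(w,v)$. The diagram contains a vertex $a$ with three pairwise orthogonal neighbors $a_i$. We take $\varnothing$ and $\{1\},\{2\},\{3\}$ if $n\ge3$, and $(2,2)$ and $(1,1),(2,3),(3,2)$ if $n=2$. For $j\ne i$, the operator $x_{a_j}$ kills $\omega(a_i,a)$ on both sides. By Lemma~\ref{fork}, $\omega=\omega(a_i,a)$ does not depend on $i$, and it commutes with $a$ and $a_1$.

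Consequently $x_{a_1}\omega=0$, and conjugating by $aa_1a$ gives $x_a\omega=0$. Moreover, the image of $\omega$ lies in that of $e-1$, for every conjugate $e$ of $a$ in $\langle a,a_1\rangle$. For any other vertex $t$, we have $x_t(e-1)=0$ for one of these conjugates. So all vertices fix the image of $\omega$ pointwise, and $\omega=0$. Step~1 follows from Lemma~\ref{edges}(2).

\emph{Step 2: $V$ is a Burau representation.} For $v\to w$, define $\theta_{vw}\colon x_wV\to x_vV$ as the restriction of $-x_v$. By Step~1, it is injective, and it intertwines the actions of $w$ and $v$, because $v\,x_vx_w=-x_vx_wx_vx_w=x_v\,w\,x_w$. For a triangle $u\to v\to w$ we have $(v^{-1}x_uv)x_w=0$. This reads $x_ux_w=-x_ux_vx_w$, that is, $\theta_{uw}=\theta_{uv}\theta_{vw}$.

Let $v_0=(d-1,\dots,d-1)$, and choose an eigenvector $e_{v_0}\in x_{v_0}V$ of $v_0$, with eigenvalue $q$. Transport it to each vertex $v$ by the maps $\theta$, decreasing one coordinate at a time. The result $e_v$ does not depend on the route, since each unit square is a union of two triangles. By the same triangle rule, $\theta_{vw}e_w=e_v$ for every arrow. Hence
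\begin{equation}\label{burau}
x_ve_w=\begin{cases}(q-1)e_v&\text{if }v=w,\\-e_v&\text{if }v\to w,\\q\,e_v&\text{if }w\to v,\\0&\text{otherwise.}\end{cases}
\end{equation}

For any $q\in\C^*$, these formulas define a representation $M_q$ of $G[\Gamma_{d,n}]$ on the space with basis $(e_v)$. Indeed, they give $x_vx_w=0$ for orthogonal vertices, $\omega(v,w)=0$ for adjacent ones, and $x_w\,u\,x_v=x_u\,v\,x_w=0$ for triangles. A submodule of $M_q$ which is not fixed pointwise contains one $e_v$, and hence all of them. So $V$ is the quotient of $M_q$ by its fixed vectors, and it is determined by $q$.

\emph{Step 3: there are at most $d$ values of $q$.} The determinant of the matrix of coefficients in~\eqref{burau} is a polynomial in $q$, equal to $\pm1$ at $q=0$. So $M_q$ is irreducible for all but finitely many $q$. Therefore the central element $\delta^d$ acts on every $M_q$ by a scalar $s(q)$, which is a Laurent polynomial in $q$. Each vertex has determinant $q$, and $\delta$ is a product of $\dim M_q$ vertices. Comparing determinants, we get $s(q)=\varepsilon q^d$ for a constant $\varepsilon\neq0$.

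We claim that $s(q)=1$ for our $V$. This is clear if $M_q$ has a nonzero fixed vector. Otherwise $V=M_q$ has dimension $(d-1)^n$, and each meridian fixes a hyperplane. By Lemma~\ref{eta}, $\eta$ then has a nonzero fixed vector.
\end{proof}

A \emph{pivot} in $\Gamma$ consists of a path $s_1,\dots,s_5$, a connected diagram $\Lambda$ containing a path with four vertices, and a homomorphism from $G[\Lambda]$ to the centralizer of $s_5$ which sends the ends of some edge to $s_1,s_2$. Except in two cases, $\Lambda$ will be a subdiagram which contains $s_1,s_2$ and is orthogonal to $s_5$. The eigenspace argument in the next lemma is in the spirit of~\cite{Fo,FH,Ko}.

\begin{lem}\label{pivot}
If a connected diagram $\Gamma$ has a pivot with diagram $\Lambda$, then every non-cyclic representation $V$ of $G[\Gamma]$ with $\dim V<2m(\Lambda)$ satisfies {\rm(R)}.
\end{lem}

\begin{proof}
As a $G[\Lambda]$-module, $V$ is not cyclic, and it has a filtration whose quotients embed in eigenspaces of $s_5$. By Lemma~\ref{edges}(3), some eigenspace $\ker(s_5-\lambda)$ is not cyclic, so its dimension is at least $m(\Lambda)$. Then the $G[\Lambda]$-module $(s_5-\lambda)V$ has dimension less than $m(\Lambda)$. Hence it is cyclic, which gives~(R).
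\end{proof}

\begin{lem}\label{bound}
Let $\Gamma=P\otimes R$, where $P$ is a path with $k\ge3$ vertices and $R$ is connected. If $\Gamma$ has a pivot with diagram $\Lambda$, then $m(\Gamma)\ge\min\{2m(\Lambda),(k-1)|R|\}$.
\end{lem}

\begin{proof}
Let $V$ be non-cyclic of dimension $m(\Gamma)<2m(\Lambda)$. It is irreducible by Lemma~\ref{edges}(3). By Lemmas~\ref{pivot} and~\ref{central}, we may assume that $x_vx_w=0$ for orthogonal vertices. For adjacent vertices we have $x_vx_w\ne0$. Otherwise $x_wx_v=0$ too, by Lemma~\ref{edges}(2), and $V$ would be cyclic.

Consider the matrix of operators $\bigl(x_{(i,v)}\,x_{(j+1,w)}\bigr)$, with rows $(i,v)$ and columns $(j,w)$, where $1\le i,j\le k-1$ and $v,w\in R$. It factors through $V$, so its rank is at most $\dim V$. Its entries with $j>i$ vanish. Each block $i=j$ is triangular with nonzero diagonal entries, because $R$ is acyclic. So the rank is at least $(k-1)|R|$.
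\end{proof}

\begin{prop}\label{lower}
Let $P$ be a path with $k\ge5$ vertices, and let $R$ be a product of paths, all with arbitrary orientations. Then $m(P\otimes R)\ge(k-1)|R|$.
\end{prop}

\begin{proof}
We argue by induction on $|R|$. The case $|R|=1$ was noted after Lemma~\ref{edges}. Write $R=Q\otimes R'$, where $Q$ is a path with $l\ge2$ vertices. A pivot in $P\otimes Q$ given by a subdiagram $\Lambda_0$ yields a pivot in $P\otimes R$ given by $\Lambda_0\otimes R'$. In particular, a path with $k'+2$ vertices in $P\otimes Q$ yields a pivot with $\Lambda=P'\otimes R'$, where $P'$ consists of its first $k'$ vertices. By Lemma~\ref{bound}, it suffices to find a pivot with $2m(\Lambda)\ge(k-1)l|R'|$. We call $i$ the row of the vertex $(i,j)\in P\otimes Q$.

\emph{Case $l\ge4$.} Let $\Lambda_0$ consist of the $(i,j)$ with $j\le l-2$. Let $i\in\{1,2\}$ be maximal such that $(i,l-2)$ is adjacent to $(1,l-1)$. The path
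\[
(i+2,l-2),\ (i+1,l-2),\ (i,l-2),\ (1,l-1),\ (1,l)
\]
completes $\Lambda_0$ to a pivot, and $2(l-2)\ge l$.

\emph{Case $l=3$.} Take all the vertices $(i,1)$ and $(i,3)$, together with $(k,2)$. For $j=1,3$, remove $(k,j)$ if $(k-1,j)$ is adjacent to $(k,2)$. We obtain a path with at least $2k-1$ vertices. So we may take $k'=2k-3$, and $2(k'-1)\ge3(k-1)$.

\emph{Case $l=2$.} Row $2$ has a vertex $y$ with exactly one neighbor in row $1$, and row $k-1$ has a vertex $y'$ with exactly one neighbor in row $k$. Join $y$ to $y'$ by a shortest path through rows $3,\dots,k-2$, and add both vertices of row $1$ and of row $k$. We obtain a path with at least $k+2$ vertices, so we may take $k'=k$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main1}]
We will exhibit a pivot in $\Gamma_{d,n}$ with $2m(\Lambda)>\beta$. By Lemma~\ref{pivot}, every non-cyclic irreducible representation of dimension at most $\beta$ then satisfies~(R). By Lemma~\ref{Hj}, the $H_j$ give $d$ twist classes of such representations, and by Proposition~\ref{count} there are no others. Below, lower bounds for $m$ come from Proposition~\ref{lower} unless stated otherwise, and omitted coordinates of $s_1,\dots,s_5$ are equal to $1$.

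\emph{Case $d\ge6$.} The case $l\ge4$ above gives $\Lambda=A_{d-1}\otimes A_{d-3}\otimes A_{d-1}^{\otimes(n-2)}$. We have $\beta\le(d^2-3d+3)(d-1)^{n-2}$ and $2(d-2)(d-3)>d^2-3d+3$.

\emph{Case $d=5$.} The diagram $A_4\otimes A_4$ contains the path
\[
(1,4),(1,3),(1,2),(1,1),(2,1),(3,1),(4,2),(4,3),(4,4),(3,4).
\]
So $k'=8$, and $2m(\Lambda)\ge14\cdot4^{n-2}>\beta$.

\emph{Case $d=4$.} Let $s_1,\dots,s_5$ be $(3,2),(2,1),(1,1),(1,2),(1,3)$. The subdiagram $\Sigma=\{(i,j)\mid i\ge j\}$ of $A_3\otimes A_3$ has six vertices and is orthogonal to $(1,3)$.

If $n\ge3$, let $\Lambda=\Sigma\otimes A_3^{\otimes(n-2)}$. The diagram $\Sigma\otimes A_3$ contains the path
\[
(1,1,3),(1,1,2),(1,1,1),(2,1,1),(3,2,1),(3,3,2),(3,3,3),(3,2,3),(3,1,3).
\]
So $\Lambda$ has a pivot with $k'=7$. Lemma~\ref{bound}, with $P=A_3$, gives $m(\Lambda)\ge12\cdot3^{n-3}$, while $\beta\le21\cdot3^{n-3}$.

If $n=2$, then $\beta=7$. Let $e=s_3s_2\,(3,1)\,s_2^{-1}s_3^{-1}$. In the braid group of the path $s_3,s_2,(3,1)$, the element $e$ braids with $s_3$ and commutes with $s_2$. It commutes with $s_1$ by the relation of the triangle $s_2\to(3,1)\to s_1$. Thus $e,s_3,s_2,s_1,(3,3)$ satisfy the relations of $A_5$ and commute with $s_5$. We take $\Lambda=A_5$, with $m(\Lambda)\ge4$.

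\emph{Case $d=3$.} We write sets as strings of digits. If $n\ge5$, let $P$ be the path $1,12,2,23,3$ in the first three coordinates, and let $Q$ be the path $4,45,5$ in the next two. Take $\Lambda=P\otimes Q\otimes A_2^{\otimes(n-5)}$ and the path $24,124,14,134,13$. Then $m(\Lambda)\ge12\cdot2^{n-5}$, while $\beta\le22\cdot2^{n-5}$.

If $n=4$, then $\beta=11$. Take the path $34,3,13,1,12$, and let $\Lambda$ consist of the nine sets incomparable with $12$. This is a product of two paths with three vertices. It has the pivot formed by the path $14,4,34,3,13$ and the subdiagram $\{14,4,234,23\}$, which is a path. So $m(\Lambda)\ge6$ by Lemma~\ref{bound}.

If $n=3$, then $\beta=6$. Write $t_X$ for the generator $X$, and take the path $t_1,t_{12},t_2,t_{23},t_3$. For $i=1,2$, set
\[
f_i=t_\varnothing^{-1}t_{i3}t_\varnothing=t_{i3}t_\varnothing t_{i3}^{-1}.
\]
The elements $f_1$ and $f_2$ commute, and $f_i$ commutes with $t_i$ and $t_3$ by~\eqref{tri}. Conjugating the triangle $\varnothing\to2\to12$ by $t_{13}$, we see that $g_1=f_1t_2f_1^{-1}$ braids with $t_2$ and commutes with $t_{12}$. Symmetrically, $g_2=f_2t_1f_2^{-1}$ braids with $t_1$ and commutes with $t_{12}$. The groups $\langle f_1,t_2\rangle$ and $\langle f_2,t_1\rangle$ commute. Hence $g_1,t_2,t_{12},t_1,g_2$ satisfy the relations of $A_5$ and commute with $t_3$. Again we take $\Lambda=A_5$.
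\end{proof}

We record what this proof shows about~(R).

\begin{corl}\label{Rstd}
An irreducible representation of $\Pi$ which satisfies {\rm(R)} is standard.\qed
\end{corl}

\section{Proofs for the quadratic range}\label{sec5}

In larger dimensions we cannot find a large eigenspace directly. We begin instead with a weaker relation:
\begin{equation}\tag{R$'$}
(s_1-s_2)(s_4-s_5)=0.
\end{equation}

\begin{lem}\label{tensor}
Let $K=(s_1,s_2,\dots)$ be a path in a diagram $\Gamma$. Let $\Lambda_1,\dots,\Lambda_k$, with $k\ge2$, be pairwise orthogonal connected subdiagrams, each containing four consecutive vertices of $K$. Suppose that $m(\Lambda_i)\ge m\ge3$ for all $i$. Then every representation $V$ of $G[\Gamma]$ with $\dim V<\binom k2m^2$ satisfies {\rm(R$'$)}.
\end{lem}

\begin{proof}
Consider the composition factors of $V$ under $\prod G[\Lambda_i]$. Each is a tensor product. If it is non-cyclic for $r$ of the groups, then its dimension is at least $m^r\ge\binom r2m^2$. So there are $i\ne j$ such that no factor is non-cyclic for both $\Lambda_i$ and $\Lambda_j$.

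The four given vertices of $\Lambda_i$ define a homomorphism $\C[\BB_5]\to{\rm End}(V)$. Let $I_i$ be the image of the kernel of $\C[\BB_5]\to\C[\Z]$. Since the commutator subgroup of $\BB_5$ is perfect, $I_i^2=I_i$. The same holds for $I_j$, which commutes with $I_i$. Thus $I_iI_j$ is idempotent. It kills every composition factor, so it is also nilpotent, and $I_iI_j=0$. This gives (R$'$) for some pair of orthogonal edges of $K$, and all such pairs are conjugate in the braid group of $K$.
\end{proof}

\begin{prop}\label{scalar}
Let $\Gamma$ be a diagram with a path $s_1,\dots,s_{13}$. Assume that:
\begin{itemize}
\item[(a)] some vertex $s_0$ outside the path is adjacent to $s_3$ and to no other $s_i$;
\item[(b)] for $i=1,2$, every vertex outside the path which is adjacent to $s_i$ and $s_{i+2}$ is also adjacent to $s_{i+1}$.
\end{itemize}
Then every irreducible representation of $G[\Gamma]$ which satisfies {\rm(R$'$)} satisfies {\rm(R)}.
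\end{prop}

\begin{proof}
We view $\BB_{14}$ as the mapping class group of a disk with $14$ punctures, acting through $s_1,\dots,s_{13}$, and we identify half-twists with their arcs. For a subdisk $D$, consider the algebra of operators generated by the braids supported in $D$. Let $I(D)$ be its ideal generated by the differences of half-twists supported in $D$. This ideal is generated by the differences $a-a'$ of arcs which meet exactly in one common endpoint. So, by (R$'$) and a change of coordinates,
\begin{equation}\label{disks}
I(D)\,I(D')=0\quad\text{whenever }D\cap D'=\varnothing.
\end{equation}

A \emph{frame} is a tuple of half-twists $(a,a';b_1,b_2,b_3)$, where $a$ and $a'$ meet exactly in one common endpoint, and all other pairs of arcs are disjoint. All frames are conjugate in $\BB_{14}$. With a frame we associate the operator
\[
\gamma=b_3+b_1^{-2}\bigl((a-b_1)a'+b_1b_2\bigr)(a-b_3).
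\]
It will turn out to be the scalar $\lambda$. It has the following three properties.

(i) \emph{$\gamma$ is symmetric in $a$ and $a'$.} Indeed, by the braid relation, exchanging them changes $b_1^2\gamma$ by
\[
(b_1-b_3)(aa'-a'a)+b_1(b_2-b_3)(a-a'),
\]
which vanishes by~\eqref{disks}.

(ii) \emph{$\gamma$ commutes with every half-twist $a''$ disjoint from $a,b_1,b_2,b_3$.} By~\eqref{disks}, we have
\begin{equation}\label{four}
(a-b_1)(a''-b_2)=0=(a''-b_2)(a-b_3).
\end{equation}
The commutator of $b_1^2\gamma$ with $a''$ is $(a-b_1)(a'a''-a''a')(a-b_3)$. By~\eqref{four}, we may replace $a''$ by $b_2$ in this expression, and so it vanishes.

(iii) \emph{Let $b'$ meet $b_k$ exactly in one common endpoint and be disjoint from the other four arcs. Then $\gamma$ does not change when $b_k$ is replaced by $b'$. In particular, $\gamma$ commutes with $b'$.} Choose disjoint disks $D\supset b_k\cup b'$ and $D'$ containing the other four arcs. The operator $\gamma$ is a Laurent polynomial in $b_k$, with coefficients in the algebra of $D'$, and $b_k^r-b'^{\,r}\in I(D)$ for all $r$. By~\eqref{disks}, we may compute the change modulo $I(D')$, that is, after replacing the other four half-twists by a single one, $y$. For each $k$, this substitution turns $\gamma$ into $y$, which does not involve $b_k$.

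Now let $\gamma$ be the operator of the frame $(s_2,s_3;s_7,s_{10},s_{13})$. It commutes with $s_5,s_7,s_{10},s_{13}$ by construction, with the other $s_i$, $i\ge6$, by~(iii), and with $s_1$ and $s_4$ by~(i) and~(ii). For $s_2$ and $s_3$, we apply Lemma~\ref{fork} to the vertex $s_3$ and its neighbors $s_2,s_4,s_0$, with $F(a,a')$ given by the formula for $\gamma$ and $(b_1,b_2,b_3)=(s_7,s_{10},s_{13})$.

Let us check the hypotheses of that lemma which involve $s_0$. The group $\langle s_0,\dots,s_5\rangle$ commutes with the $b_k$. In this group, the edge $(s_3,s_0)$ is conjugate to $(s_2,s_3)$, so $F$ is symmetric on it. The pairs $\{s_0,s_2\}$ and $\{s_0,s_4\}$ can be moved, through $\{s_0,s_1\}$ and $\{s_0,s_5\}$, to $\{s_3,s_1\}$ and $\{s_3,s_5\}$. So they satisfy~\eqref{four}, in either order, and the computation in~(ii) applies to them.

Thus $\gamma$ commutes with $\BB_{14}$, and all frames give the same operator. Let $t$ be a vertex outside the path. We claim that $t$ commutes with all the members of some frame. By Lemma~\ref{edges}(1), it commutes with a half-twist $b_k$ in each of the groups $\langle s_6,s_7\rangle$, $\langle s_9,s_{10}\rangle$ and $\langle s_{12},s_{13}\rangle$. Record by a word in $\{0,1\}^4$ which of $s_1,\dots,s_4$ are adjacent to $t$. A letter $0$ in position $i$ gives an arc from puncture $i$ to puncture $i+1$ which commutes with $t$. A subword $11$ in positions $i,i+1$ gives such an arc from $i$ to $i+2$, passing just above or below $i+1$. By~(b), the word is neither $0101$ nor $1010$. So it contains $00$, $011$, $110$ or $1111$, and we get two consecutive arcs $a,a'$. This proves the claim.

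Hence $\gamma$ commutes with $G[\Gamma]$, and it is a scalar $\lambda$. Finally, compute $\gamma$ with the frame $(s_7,s_8;s_{10},s_{12},s_5)$. These arcs lie in a disk $D'$ disjoint from $s_1\cup s_2$, and $\gamma\equiv s_5$ modulo $I(D')$. By~\eqref{disks}, $(s_5-\lambda)(s_1-s_2)=0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main2}]
For (1) and (2), it suffices to check the hypotheses of Lemma~\ref{tensor} and Proposition~\ref{scalar}, and then to apply Corollary~\ref{Rstd}. As before, omitted coordinates are equal to $1$.

(1) Let $s_1=(1,1)$, $s_2=(2,1)$, $s_i=(i,2)$ for $3\le i\le d-1$, and $s_0=(3,3)$. Condition~(a) is clear. Outside the path, the only common neighbor of $s_1$ and $s_3$ is $(2,2)$, and the only common neighbor of $s_2$ and $s_4$ is $(3,1)$. So~(b) holds. Choose $k$ pairwise orthogonal intervals of $l$ vertices in $A_{d-1}$, and let $\Lambda_i$ consist of the vertices whose first coordinate lies in the $i$-th interval. By Proposition~\ref{lower}, $m(\Lambda_i)\ge(l-1)(d-1)^{n-1}$.

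(2) In set notation, take the path $1,12,2,23,\dots,6,67,7$ and $s_0=28$. Again~(a) is clear. For $i=1,2$, the vertices $s_i$ and $s_{i+2}$ are incomparable, and $s_{i+1}$ is their coordinatewise maximum or minimum. A common neighbor $t$ lies above both or below both. Then $\pm(t-s_{i+1})$ is the maximum or minimum of two vectors in $\{0,1\}^n$, which proves~(b). Let $\Lambda_1$ and $\Lambda_2$ be the products of the paths $s_1,\dots,s_6$ and $s_8,\dots,s_{13}$ in $A_{d-1}^{\otimes7}$ with $A_{d-1}^{\otimes(n-7)}$. By Proposition~\ref{lower}, $m(\Lambda_i)\ge5(d-1)^{n-7}$.

We have $\beta\le(d-1)^n$. For $d\ge14$, part (1) with $k=2$ and $l=\lfloor d/2\rfloor-1$ gives $N+1\ge\beta^2/9$. For $d\le13$ and $n\ge8$, part (2) gives $N+1\ge12^{-14}\beta^2$. Only finitely many pairs $(d,n)$ remain, and for them $N\ge\beta$. This proves the existence of $c$.

For large $d$, take $k=\lfloor\sqrt d\rfloor$ and $l=\lfloor d/k\rfloor-1$ in (1). We get $N\ge\bigl(\frac12-O(d^{-1/2})\bigr)\beta^2$, uniformly in $n$. On the other hand, for $d\ge4$ the image of $\Pi$ is Zariski dense in the symplectic or orthogonal group of $H_0$~\cite{Be}. So, for large $d$, the representation $\bigwedge^2H_0$ has an irreducible summand of codimension at most one, which is too large to be standard. Hence $N<\binom\beta2$.
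\end{proof}

\section{Proofs for homomorphisms and families}\label{sec6}

\begin{proof}[Proof of Corollary~\ref{cor1}]
By Theorem~\ref{main1}, the least dimension of an irreducible representation which is not a character is $\beta-1$. Such representations of dimension at most $\beta$ form exactly $d$ twist classes. So $\Pi$ determines $\beta$ and $d$, and therefore $n$. An automorphism permutes these classes. It preserves the class of $H_0$, which is the only one of its dimension.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor2}]
(1) By Theorem~\ref{main1} and Lemma~\ref{edges}(3), the action on the homology of the surface is cyclic. The diagram $\Gamma_{d,n}$ contains a path with four vertices, and the perfect group $[\BB_5,\BB_5]$ is mapped to the Torelli group. The latter is residually nilpotent~\cite{BL}, so this image is trivial, and Lemma~\ref{edges}(2) applies.

(2) By the same results, $h=g$ and $\varphi$ is a twist of $H_0$ over $\C$. A meridian acts on $H_0$ as a transvection, so its trace under $\varphi$ is $2g\lambda$. Thus $\lambda$ is a rational algebraic unit, that is, $\lambda=\pm1$. After removing the twist, the two representations are isomorphic over $\mathbb Q$. The lattice $L=H^{n-1}(X_f,\Z)$ is unimodular and is generated by the vanishing cycles, which form one orbit up to sign. By the Picard--Lefschetz formula, $L/pL$ is therefore irreducible for every prime $p$. So every invariant lattice in $L\otimes\mathbb Q$ is a multiple of $L$.
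\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor3}]
The covering in (1) defines a polarized variation of Hodge structure with one Hodge type, and the family in (2) defines one with two Hodge types. Both have rank at most $N$. By Deligne's theorem, they are direct sums of variations whose local systems are standard. By (H1), a twist of $H_j$ has at least two Hodge types if $\sigma\ge2d-1$, and at least three if $\sigma\ge3d-1$. So only characters occur. In (1), the monodromy then factors through the winding number of the discriminant. In (2), the Hodge filtration is flat, so the family is isotrivial.
\end{proof}

\section{Additional remarks}

\begin{rem}
Plane cubics must be excluded. The group $\Pi_{3,2}$ surjects onto ${\rm SL}_2(\Z)$, which has a continuous family of irreducible two-dimensional representations that are not twists of one another.
\end{rem}

\begin{rem}
The group $\pi_1(U/\C^*)$ is the quotient of $\Pi$ by the loop $\theta\mapsto e^{i\theta}f$. So its irreducible representations of dimension at most $N$ are the standard representations on which this loop acts trivially.
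\end{rem}

\section{Some open questions}

Theorem~\ref{main2} is asymptotically sharp only as $d\to\infty$. For fixed $d$ it gives the correct order of growth in $n$, with a poor constant. For the finitely many pairs with $d\le13$ and $n\le7$, we have proved only that $N\ge\beta$.

\begin{problem}
Determine $N(d,n)$. For all but finitely many $(d,n)$, is every smallest non-standard irreducible representation a twist of a summand of some $\bigwedge^2H_j$?
\end{problem}

\begin{problem}
Let $g=\binom{d-1}2$. Classify the homomorphisms from $\Pi_{d,2}$ to the mapping class group of genus $g$, and determine the outer automorphism group of $\Pi_{d,n}$.
\end{problem}

\end{document}
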